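# Full flexibility of isometric immersions in linear codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<\alpha<1$ and let $g$ be a $C^{2\alpha}$ metric on a compact $d$-manifold. We prove that every strictly short immersion or embedding into $\mathbb R^{3d-1}$ is a uniform limit of isometric ones of class $C^{1,\alpha}$. For $d\le4$, the space $\mathbb R^{3d-2}$ suffices. The codimension previously needed to reach every $\alpha<1$ was quadratic in $d$, even on a ball. Both the linear growth of the codimension and the Hölder exponent are optimal.

## 1. Results

Let $d\ge2$, $d_*=d(d+1)/2$ and $u^*e=(\nabla u)^T\nabla u$. A map is *strictly short* if $u^*e<g$. By $C^{2\alpha}$ we mean $C^{0,2\alpha}$ if $\alpha\le\frac12$, and $C^{1,2\alpha-1}$ if $\frac12<\alpha<1$.

Let $\mathrm{Flex}(d,k,\alpha)$ be the following statement.

> Let $M$ be a compact subset of a smooth $d$-manifold. On a neighbourhood of $M$, let $g$ be a $C^{2\alpha}$ Riemannian metric and $u$ a strictly short $C^1$ immersion into $\mathbb R^{d+k}$. For every $\varepsilon>0$ there is a $C^{1,\alpha}$ map $\tilde u$ with $\tilde u^*e=g$ and $|\tilde u-u|<\varepsilon$ near $M$. If $u$ is an embedding, $\tilde u$ can be chosen to be one.

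This covers closed manifolds, compact manifolds with boundary, and closures of bounded domains.

### Previous results

*Full flexibility* means that, for $C^2$ metrics, such approximations exist for every $\alpha<1$.

- Källén [K] reached these exponents in large codimension.
- Lewicka [L] proved full flexibility for $d=k=2$ on a disc. For $C^{2\alpha}$ metrics she obtained every exponent strictly below $\alpha$.
- Cao, Hirsch, Inauen and Lewicka [CHIL], completed by Inauen and Lewicka [IL], extended this to contractible $d$-dimensional domains with $k=d(d-1)/2+1$. For compact manifolds, [CHIL] states $k=(d+1)d_*-d+1$.
- In lower codimension the known thresholds are $1/(2d-1)$ for $k=1$ (Inauen [I]), $1/d$ or $1/(d+1)$ according to parity for $k=d$ (Zhao [Z]), and $k/(k+2d_*)$ in general (Lewicka and Li [LL]).

For smooth metrics on closed surfaces, [O] announces the existence of smooth isometric immersions into $\mathbb R^4$. We do not use this.

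### New results

**Theorem 1.** $\mathrm{Flex}(d,k,\alpha)$ holds for every $\alpha\in(0,1)$ if $k\ge 2d-1$. For $d\le4$ it holds if $k\ge2d-2$.

| Codimension for $d=$ | 2 | 3 | 4 | 5 | 10 | 20 |
|---|---|---|---|---|---|---|
| Contractible domains [L, CHIL, IL] | 2 | 4 | 7 | 11 | 46 | 191 |
| Compact manifolds [CHIL] | 8 | 22 | 47 | 86 | 596 | 4391 |
| Theorem 1 | 2 | 4 | 6 | 9 | 19 | 39 |

Already for $d=k=2$, Theorem 1 extends [L] to the endpoint exponent, to all compact surfaces, and to embeddings.

**Theorem 2 (lower codimension).** $\mathrm{Flex}(d,k,\alpha)$ holds in each of these cases:

1. $k\ge\lfloor (m+1)^2/4\rfloor$ and $0<\alpha<m/(2d-m)$, for some integer $1\le m\le d$;
2. $1\le k\le d$ and $0<\alpha<k/(3d-k)$.

Thus codimension $2$ allows every $\alpha<1/(d-1)$, and codimension $d$ allows every $\alpha<1/2$. The case $m=1$ recovers Inauen's exponent.

**Theorem 3 (sharpness).**

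(a) Let $j=\lfloor d/4\rfloor\geq1$. If $k<2j$ and $\alpha>1-\frac1{4j}$, then $\mathrm{Flex}(d,k,\alpha)$ fails, even for an analytic metric on a ball.

(b) The $C^{2\alpha}$ metric $(1+|x|^{2\alpha})^2e$ has no $C^{1,\alpha'}$ isometric immersion near $0$ with $\alpha'>\alpha$, in any codimension.

(c) If $d\ge13$, a smooth metric whose curvature tensor at a point is generic has no $C^{1,1}$ isometric immersion into $\mathbb R^{3d-1}$ near that point.

So the least codimension for full flexibility lies between $2\lfloor d/4\rfloor$ and $2d-1$. We do not determine its exact value. Theorem 3 uses classical obstructions; for the optimality in (b), compare [K].

### Method

A general metric defect needs about $d^2/2$ directions of corrugation. Earlier proofs of full flexibility reserve a normal direction for almost every one of them. We keep the large part of the second fundamental form concentrated near hypersurfaces in general position. The Gauss equation then lets us move the defect onto similar hypersurfaces. At most $2d-1$ of these meet at any point, so normal directions can be shared.

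The corrugations descend from Nash and Kuiper [N, Ku], and the mollification scheme from [CDS]. Removing oscillating errors by symmetric gradients follows [CHI]. Alternating directions follows [L], and the passage through a von Kármán model follows [IL]. Concentration on thin sets is inspired by Mikado flows [DS], and the chart-by-chart argument by [CS].

## 2. The model problem

For covectors write $\eta^2=\eta\otimes\eta$ and $\eta\odot\xi=\eta\otimes\xi+\xi\otimes\eta$. For a 1-form $w$ on $\mathbb R^d$, let $(\mathcal Lw)_{ij}=\partial_iw_j+\partial_jw_i$. For $v:\mathbb R^d\to\mathbb R^k$ and symmetric tensor fields $B=(B^1,\dots,B^k)$, put
$$Q_B(v)=\sum_{c=1}^k\big((dv^c)^2-2v^cB^c\big).$$
We call $c$ a *colour*. It represents a normal direction, and $B$ represents the second fundamental form. The product rule gives
$$Q_B(v+\tilde v)=Q_B(v)+Q_{B+\nabla^2v}(\tilde v)+\mathcal L\Big(\sum_c\tilde v^c\,dv^c\Big).\tag{1}$$

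Let $\mathrm{Stage}(d,k,\alpha)$ be the following statement. A bounded subset of $C_b^\infty$ is a set on which each derivative is uniformly bounded.

> There is an integer $T$ such that, for every bounded $\mathscr B\subset C_b^\infty(\mathbb R^d)$ and every $\varepsilon>0$, there are $\theta\in(0,\varepsilon)$, constant symmetric matrices $H_1,\dots,H_T$ and $C_*<\infty$ with the following property.
>
> Let the *data* $A,B,\chi_1,\dots,\chi_T$ have components in $\mathscr B$, where $A$ is a symmetric tensor field. Suppose that $\chi_1=1$ on the unit neighbourhood of $\operatorname{supp}A$, and $\chi_{s+1}=1$ on that of $\operatorname{supp}\chi_s$. Then there are smooth $v,w$ supported in $\operatorname{supp}\chi_T$ with
> $$\Big|A+\sum_s\chi_s^2H_s-Q_B(v)-\mathcal Lw\Big|\le\varepsilon\theta^{2\alpha},\qquad|\nabla^2v|\le\varepsilon\theta^{\alpha-1},\qquad\|v\|_{C^2}+\|w\|_{C^2}\le C_*.$$

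This statement persists when $k$ increases, since extra colours can be left unused.

**Proposition 4.** $\mathrm{Stage}(d,k,\alpha)$ implies $\mathrm{Flex}(d,k,\alpha)$.

We prove this in Section 6.

**Convention for Sections 2–5.** All objects may depend on the data and on a large parameter $K$. A *constant* is independent of both, but may depend on $\mathscr B$ and on the number of operations performed. We write $f=O(K^p)$ if $K^{-p}f$ and each of its derivatives are bounded by constants. Only finitely many operations are performed, and $K$ is chosen last.

A *state* is a pair $(A,B)$. We use two operations on states.

- A **correction** takes the next unused cutoff $\chi$, a constant matrix $H$, and $v,w$ supported in $\operatorname{supp}\chi$. It produces
$$\big(A+\chi^2H-Q_B(v)-\mathcal Lw,\ B+\nabla^2v\big).$$
- A **zoom** $(h,\lambda)$, with $\lambda\in[0,\infty)^d$, passes to the coordinates $x_i'=K^{\lambda_i}x_i$ and sets
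$$A'_{ij}=K^{2h-\lambda_i-\lambda_j}A_{ij},\qquad B'_{ij}=K^{h-\lambda_i-\lambda_j}B_{ij}.$$

Zooms commute with corrections if we put $v'=K^hv$ and $w_i'=K^{2h-\lambda_i}w_i$, and transform $H$ like $A$. By (1), the result of $T$ corrections and any zooms, read in the original coordinates, is therefore
$$\Big(A+\sum_s\chi_s^2H_s-Q_B(v)-\mathcal Lw,\ B+\nabla^2v\Big).$$
In all our constructions, once $K$ is fixed, the $H_s$ are independent of the data and $v,w$ are bounded in $C^\infty_b$ uniformly in the data.

Call $(h,\lambda)$ *attainable* if a fixed number of operations, whose zooms add up to $(h,\lambda)$, carries every state with $A,B=O(K)$ to another such state. Attainable pairs can be added, and the entries of $\lambda$ can be permuted. Write $\mathbf 1=(1,\dots,1)$ and $|\lambda|=\sum\lambda_i$.

**Lemma 5.** If $(nh,n\lambda+2\cdot\mathbf 1)$ is attainable for all $n\in\mathbb N$, then $\mathrm{Stage}(d,k,\alpha)$ holds for $0<\alpha<\min\{1,\,dh/|\lambda|-1\}$.

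*Proof.* Adding the cyclic permutations shows that $(h',l\mathbf 1)$ is attainable, where $h'=dnh$ and $l=n|\lambda|+2d$. Fix $n$ so large that $h'>(1+\alpha)l+1$, and put $\theta=K^{-l}$. In the original coordinates, the two parts of the final state are bounded by
$$CK^{1+2l-2h'}=o(\theta^{2\alpha})\qquad\text{and}\qquad CK^{1+2l-h'}=o(\theta^{\alpha-1}).$$
The initial $B$ is also $o(\theta^{\alpha-1})$. Take $K$ large. ∎

Each construction below begins with the zoom $(0,2\cdot\mathbf 1)$. After this *initial zoom*, $A,B=O(K^{-3})$. Moreover, $A$ and the cutoffs are $O(1)$ functions of $x/K$, and the unit neighbourhoods in the nesting condition have become $K^2$-neighbourhoods.

## 3. Waves

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\langle\cdot\rangle$ denote the mean over $t\in\mathbb T$. A *profile* is an $O(1)$ function on $\mathbb R^d\times\mathbb T$, possibly tensor valued. For a fixed covector $\eta$, call a tensor field *$\eta$-adapted* if it has the form
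$$B=Kb\,\eta^2+\eta\odot\beta+K^{-1}\Gamma,\qquad b,\beta,\Gamma=O(1).$$
The *wave* with scalar profile $\Psi$ is $v(x)=K^{-1}\Psi(x,K\eta\cdot x)$. It satisfies
$$\nabla^2v=K\Psi_{tt}\,\eta^2+\eta\odot d_x\Psi_t+K^{-1}\nabla_x^2\Psi.\tag{2}$$

**Lemma 6.** For $\eta$-adapted $B$, define the energy and flux of $\Psi$ by
$$\mathsf E=\langle\Psi_t^2-2b\Psi\rangle,\qquad\mathsf J=\langle\Psi_t\,d_x\Psi-2\Psi\beta\rangle.$$
There are a 1-form $w$ and a profile $R$, both vanishing outside the $x$-support of $\Psi$, such that
$$(dv)^2-2vB+\mathcal Lw=\mathsf E\,\eta^2+K^{-1}\eta\odot\mathsf J+K^{-2}R(x,K\eta\cdot x).$$

*Proof.* We have
$$(dv)^2-2vB=(\Psi_t^2-2b\Psi)\eta^2+K^{-1}\eta\odot(\Psi_td_x\Psi-2\Psi\beta)+K^{-2}\big((d_x\Psi)^2-2\Psi\Gamma\big).$$
Define mean-zero profiles $f,\xi$ by
$$f_t=\Psi_t^2-2b\Psi-\mathsf E,\qquad\xi_t=\Psi_td_x\Psi-2\Psi\beta-\mathsf J-\tfrac12d_xf.$$
Take $w=-\frac1{2K}f\eta-K^{-2}\xi$, evaluated at $(x,K\eta\cdot x)$. The identity then holds with $R=(d_x\Psi)^2-2\Psi\Gamma-\mathcal L_x\xi$. ∎

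**Lemma 7.** Fix an arc $I\subset\mathbb T$. Let the functions $\omega,f$ and the 1-form $J$ be $O(1)$, with $f\ge1+d\,|J|$. There is a profile supported in $\operatorname{supp}\omega\times I$ with mean zero, energy $\omega^2f$ and flux $\omega^2J$.

*Proof.* Choose a smooth $p(t)$ supported in a given subarc, with $\langle p\rangle=0$ and $\langle p'^2\rangle=1$. Let $q=\kappa p'$, where $\kappa>0$ is chosen so that $\langle q'^2\rangle=1$. Then $\langle p'q'\rangle=0$ and $\langle p'q\rangle=-\langle pq'\rangle=\kappa$. Hence
$$r(x)\big(p(t)\cos(x_i/\kappa)\pm q(t)\sin(x_i/\kappa)\big)$$
has mean zero, energy $r^2$ and flux $\pm r^2dx_i$. Add $2d$ such profiles, supported in disjoint subarcs of $I$, with $r=\omega\sqrt{f/(2d)\pm J_i/2}$. ∎

## 4. One direction for each colour

Let $V$ be a set of coordinate indices. Suppose some colours have been assigned covectors $\eta_c\in\operatorname{span}\{dx_i:i\in V\}$, and that for these colours $B^c$ is $\eta_c$-adapted. Suppose also that
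$$A=\sum_c\big(f_c\eta_c^2+K^{-1}\eta_c\odot J_c\big)+O(K^{-2}),\tag{3}$$
where $f_c,J_c=O(1)$ are supported in $\operatorname{supp}A$.

Apply Lemmas 7 and 6 with $\omega=\chi$, $f=\Lambda+f_c$ and $J=J_c$, where $\Lambda$ is a large constant. This gives a correction with $H=\Lambda\sum\eta_c^2$, which we call a *$V$-step*. The new $K^2A$ is a sum of profiles evaluated at $(x,K\eta_c\cdot x)$. By (2), the new $B^c$ has the $\eta_c$-adapted form, with coefficients of the same kind. All these functions become $O(1)$ after any zoom with $\lambda_i\ge1$ for $i\in V$.

**Proof of Theorem 2(1).** Split the indices into sets $V,W,P$ of sizes $\lceil m/2\rceil$, $\lfloor m/2\rfloor$ and $d-m$. Assign one colour to each $dx_i$ with $i\in V$, and one to each $dx_i+dx_j$ with $i<j$ in $V$. Do the same for $W$. This uses $\lfloor(m+1)^2/4\rfloor$ colours.

For the $V$-colours, (3) holds provided that $A_{ij}=O(K^{-\nu})$ whenever $\nu\in\{0,1,2\}$ of the two indices $i,j$ lie outside $V$. This is true after the initial zoom. Perform a $V$-step, then zoom with
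$$h=1,\qquad\lambda_i=0\ \text{ on }W,\qquad\lambda_i=1\ \text{ elsewhere}.$$
Now $A$ satisfies the same condition with $W$ in place of $V$. Perform a $W$-step (nothing, if $W$ is empty), zoom with $V$ and $W$ exchanged, and repeat.

Two successive zooms replace $B^c$ by $SB^cS$, where $S$ is diagonal, equal to $1$ on $V\cup W$ and to $K^{-1}$ on $P$. Since $S\eta_c=\eta_c$, each colour is again adapted when it is next used. At its first use it is $O(K^{-2})$, hence adapted. One zoom after each use it is $O(1)$.

Thus $A,B=O(K)$ after each cycle. A cycle has $h=2$ and $|\lambda|=2d-m$. Lemma 5 and Proposition 4 finish the proof. ∎

Taking $m=d$ proves Theorem 1 for $d\le4$, because then $\lfloor(d+1)^2/4\rfloor=2d-2$.

**Proof of Theorem 2(2).** Take $V=\{1,\dots,k\}$ and $\eta_c=dx_c$. Condition (3) holds if $A=O(K^{-1})$ and $A_{ij}=O(K^{-2})$ for $i,j>k$. Perform a $V$-step, then zoom with $h=3/2$, $\lambda_i=1$ on $V$, and $\lambda_i=3/2$ elsewhere.

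This restores the bounds on $A$. It replaces $B^c$ by $K^{-1/2}SB^cS$, with $S=1$ on $V$ and $S=K^{-1/2}$ elsewhere, so it preserves adaptedness. Here $dh/|\lambda|=3d/(3d-k)$. Apply Lemma 5 and Proposition 4. ∎

## 5. Sharing colours

In this section $k=2d-1$. Enumerate $\{1\}\times\{0,1,2,3,4\}^{d-1}$ as $\eta_1,\dots,\eta_N$, and call $a\in\{1,\dots,N\}$ a *type*. A homogeneous polynomial of degree at most $4$ that vanishes at every $\eta_a$ is zero. In particular, the $\eta_a^2$ span the symmetric matrices.

Write $X=x/K$ and $t_a=\eta_a\cdot x$. Let $Y^r$ denote the closed $r$-neighbourhood of a set $Y$.

For symmetric tensors define
$$(S\wedge S')_{ijpq}=S_{ip}S'_{jq}+S_{jq}S'_{ip}-S_{iq}S'_{jp}-S_{jp}S'_{iq}.$$
Let $\mathcal CA=\nabla^2\wedge A$ be the linearised curvature, and let $G(B)=\sum_cB^c\wedge B^c$. Direct expansion gives
$$\begin{gathered}\mathcal C\mathcal Lw=0,\qquad\mathcal C\big((dv)^2\big)=-\nabla^2v\wedge\nabla^2v,\qquad\mathcal C(f\eta^2)=\eta^2\wedge\nabla^2f,\\ \eta^2\wedge(\eta\odot\beta)=0,\qquad(\eta\odot\beta)\wedge(\eta\odot\beta)=-2\,\eta^2\wedge\beta^2.\end{gathered}\tag{4}$$

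### 5.1 A colouring

Use coordinates $z=(X_2,\dots,X_d,y_1,\dots,y_d)$ on $\mathbb T^k$. A *wall* is a set $\{\xi\cdot z=s\bmod 1\}$ with $\xi\in\mathbb Z^k\setminus\{0\}$. A finite family of walls is *generic* if its offsets $s$, together with $1$, are linearly independent over $\mathbb Q$. At most $k$ walls of a generic family pass through one point, because any $k+1$ integer vectors satisfy a nontrivial integer relation.

Choose generic offsets $s_a,s_{ca},s'_{ci}$, and put
$$S_a=\{\eta_a\cdot y=s_a\},\qquad Z_c=\bigcup_a\{\eta_a\cdot y=s_{ca}\}\cup\bigcup_{i\ge2}\{X_i=s'_{ci}\}.$$

**Lemma 8.** There are compact sets $P_{ca}$ with $S_a=\bigcup_{c=1}^kP_{ca}$ such that, for each $c$, the sets $Z_c,P_{c1},\dots,P_{cN}$ are pairwise disjoint.

*Proof.* We use induction on $a$. Put $O_c=Z_c\cup\bigcup_{l<a}P_{cl}$. We maintain a generic family containing $S_a,\dots,S_N$ with the following property: for every $z$, the number of $c$ with $z\in O_c$ is at most the number of its walls through $z$ other than $S_a,\dots,S_N$. This holds for $a=1$.

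A point of $S_a$ therefore lies in at most $k-1$ of the $O_c$. Cover $S_a$ by finitely many small open coordinate boxes, each assigned a colour $c$ such that its closure misses $O_c$. Enlarge the boxes slightly, so that adding the walls containing their faces keeps the family generic. Let $U_c$ be the union of the boxes of colour $c$, and set
$$P_{ca}=(S_a\cap\overline{U_c})\setminus\bigcup_{c'<c}U_{c'}.$$
These compact sets cover $S_a$, and $P_{ca}\cap O_c=\emptyset$.

Suppose $z\in P_{ca}$ for $m\geq1$ colours. For all but the largest of these, $z\in\partial U_c$. So $z$ lies on $S_a$ and on at least $m-1$ of the new walls. This preserves the property. ∎

Fix $\epsilon_0\in(0,\frac1{10})$ such that, for each $c$, the disjoint sets in Lemma 8 are at distance at least $3\epsilon_0$. Let $I_a,I_{ca},I'_{ci}$ be the closed arcs of radius $\epsilon_0$ about $s_a,s_{ca},s'_{ci}$.

### 5.2 Moving a defect to where its curvature is

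**Lemma 9.** Let $R_a,\rho_a$ be symmetric tensor profiles. Suppose that $A=\sum_aR_a(X,t_a)$ satisfies
$$\mathcal CA=\sum_a\eta_a^2\wedge\rho_a(X,t_a)+O(K^{-1}).$$
Then there are $f_a,w=O(1)$ with
$$A=\sum_af_a\eta_a^2+\mathcal Lw+O(K^{-1}),$$
where $f_a(x)=0$ unless $(X,t_a)\in\operatorname{supp}\rho_a$ or $t_a\in I_a$. Moreover, $f_a$ and $w$ vanish at $x$ if all $R_l(X,\cdot)$ and $\rho_l(X,\cdot)$ vanish.

*Proof.* In this proof $X$ is a parameter, $t_a=\eta_a\cdot y$ with $y\in\mathbb T^d$, and $\mathcal C,\mathcal L$ act in $y$.

Call an $O(1)$ function $F(X,y)$ *negligible* if it and each of its $y$-derivatives are bounded by constants times $K^{-1}$. This is equivalent to $F(x/K,x)=O(K^{-1})$. Indeed, the chain rule attaches a factor $K^{-1}$ to every $X$-derivative, and every $(X,y)$ lies within $\sqrt d/K$ of a point $(x/K,\,x\bmod\mathbb Z^d)$.

Put $\hat A=\sum R_a(X,t_a)$. Using fixed linear functionals, write $\rho_a=\sum_l\rho_{al}\eta_l^2$. By hypothesis, and then by averaging in $y$, both
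$$\mathcal C\hat A-\sum_{a,l}\rho_{al}(X,t_a)\,\eta_a^2\wedge\eta_l^2\qquad\text{and}\qquad\sum_{a,l}\langle\rho_{al}\rangle\,\eta_a^2\wedge\eta_l^2\tag{5}$$
are negligible.

Fix smooth $\mu_l$ supported in $I_l$ with mean $1$, and periodic $\phi_l$ with $\phi_l''=\mu_l-1$. For a periodic function $\rho$, let $\Phi$ be the mean-zero solution of $\Phi''=\rho-\langle\rho\rangle$. By (4),
$$\mathcal C\big(\Phi(t_a)\mu_l(t_l)\eta_l^2-\rho(t_a)\phi_l(t_l)\eta_a^2\big)=\big(\rho(t_a)-\langle\rho\rangle\mu_l(t_l)\big)\,\eta_a^2\wedge\eta_l^2.\tag{6}$$
Let $\mathcal V$ be the space of all $\mathcal C(\sum f_a\eta_a^2)$ with $f_a\in C^\infty(\mathbb T^d)$ supported in $\{t_a\in I_a\}$.

*Claim.* If real numbers $n_{al}$ satisfy $\sum n_{al}\,\eta_a^2\wedge\eta_l^2=0$, then $\sum n_{al}\,\mu_l(t_l)\,\eta_a^2\wedge\eta_l^2\in\mathcal V$.

To prove this, let $m_{al}$ be the class of $\mu_l(t_l)\eta_a^2\wedge\eta_l^2$ modulo $\mathcal V$. Taking $\rho=\mu_a$ in (6) gives $m_{al}=m_{la}$. For fixed $l$, the $m_{al}$ satisfy every linear relation satisfied by the $\eta_a^2$. Hence there is a symmetric bilinear map $m$ on symmetric matrices with $m(\eta_a^2,\eta_l^2)=m_{al}$. The quartic $\eta\mapsto m(\eta^2,\eta^2)$ vanishes at every $\eta_a$, so it vanishes identically.

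Now put $\mathsf T=\sum n_{al}(\eta_a^2\otimes\eta_l^2+\eta_l^2\otimes\eta_a^2)$. The hypothesis of the claim says that $\mathsf T_{ipjq}=\mathsf T_{iqjp}$. With its other symmetries, this makes $\mathsf T$ totally symmetric. It is therefore a linear combination of tensors $\eta^2\otimes\eta^2$. Thus $\sum n_{al}m_{al}=0$, which proves the claim.

The matrices $(n_{al})$ in the claim form a fixed finite-dimensional space. On it, choose the corresponding functions $f_a$ linearly. By (5), the matrix $(\langle\rho_{al}\rangle)$ differs negligibly from its orthogonal projection onto this space. Apply the claim to that projection, and apply (6) to each $\rho=\rho_{al}(X,\cdot)$.

We obtain $f_a(X,y)=O(1)$, with the required supports, such that $S=\hat A-\sum f_a\eta_a^2$ has $\mathcal CS$ negligible. By adding multiples of $\mu_a(t_a)$ to $f_a$, with coefficients depending on $X$, we make the $y$-mean of $S$ zero. This does not change $\mathcal CS$.

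Finally, for any symmetric matrix $S$ and any vector $\xi$,
$$|\xi|^4S_{jq}=\sum_{i,p}(\xi^2\wedge S)_{ijpq}\,\xi_i\xi_p+\Big(\xi\odot\big(|\xi|^2S\xi-\tfrac12S(\xi,\xi)\xi\big)\Big)_{jq}.$$
Applied to Fourier coefficients, this writes $S=\mathcal Lw+S'$. Here $w$ and $S'$ are obtained from $S$ and $\mathcal CS$, respectively, by fixed continuous linear operators on $C^\infty(\mathbb T^d)$. So $w=O(1)$ and $S'$ is negligible. Now substitute $(X,y)=(x/K,x)$; the $X$-derivatives of $w$ contribute $O(K^{-1})$.

Every operation was linear and acted at fixed $X$, which gives the last assertion. ∎

**Lemma 10.** Let $r>0$ be a constant. Let $\Omega_a\subset\mathbb R^d\times\mathbb T$ be closed sets containing $\mathbb R^d\times I_a$, and put
$$L(x)=\bigcap\{\ker\eta_a:(X,t_a)\in\Omega_a\}.$$
Suppose that $E=O(1)$ is a symmetric tensor field and that $\mathcal CE$ agrees on $L(x)$, at every $x$, with a tensor field that is $O(K^{-1})$. Then there are $J_a,w=O(1)$ with
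$$E=\sum_a\eta_a\odot J_a+\mathcal Lw+O(K^{-1}),$$
where $J_a(x)=0$ unless $(X,t_a)\in\Omega_a^r$. The supports of $J_a$ and $w$ lie within constant distance of $\operatorname{supp}E$.

*Proof.* We use the classical Cesàro–Volterra formula, with summation over repeated indices. On a convex set containing $0$, put
$$w_j(x)=\tfrac12\int_0^1\Big[E_{ij}(sx)x_i+(1-s)(\partial_pE_{ij}-\partial_jE_{ip})(sx)\,x_ix_p\Big]ds.$$
Then
$$(E-\mathcal Lw)_{jq}(x)=\int_0^1s(1-s)\,(\mathcal CE)_{ijpq}(sx)\,x_ix_p\,ds.\tag{7}$$
Indeed, for constant $E$ both sides vanish. For a homogeneous polynomial of degree $m\ge1$, both equal $E-\frac1m\mathcal L(Ex)+\frac1{m(m+1)}\nabla^2(E(x,x))$. The general case follows by density.

Fix a partition of unity in $X$ by lattice translates $\vartheta$ of one function, each compactly supported in an open cube $U$. Fix a partition of unity in $t\in\mathbb R$ by translates $\psi_\nu$, compactly supported in $V_\nu=(\frac{\nu-1}n,\frac{\nu+1}n)$. Choose the cubes and the integer $n$ so that $\operatorname{diam}(U\times V_\nu)<r$.

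Fix $\vartheta$. For a type $a$, call $V_\nu$ *marked* if $U\times V_\nu$ meets $\Omega_a$. In that case $U\times V_\nu\subset\Omega_a^r$. Every period contains a marked index. Replace each maximal run of unmarked $\psi_\nu$ by its sum. In the resulting partition of unity:

- each function is supported either in a marked interval or in an open interval $V$ of bounded length with $(U\times V)\cap\Omega_a=\emptyset$;
- the derivative of each function is supported in marked intervals.

Multiply these partitions over all types, evaluated at $t_a$. We get a partition of unity on $\mathbb R^d$ with bounded overlap. Each member $\psi$ is compactly supported in a bounded open convex polytope $\mathcal P$, defined by one interval for each type. Let $L$ be the common kernel of those $\eta_a$ whose interval is marked. Up to translations by $\mathbb Z^d$, only finitely many triples $(\psi,\mathcal P,L)$ can occur. This makes the following estimates uniform.

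Suppose $\vartheta(X)\psi(x)\not\equiv0$. For large $K$ we have $\mathcal P\subset KU$, and so $L\subset L(x)$ throughout $\mathcal P$. Choose a base point in each slice of $\mathcal P$ parallel to $L$, depending smoothly on the slice. This is possible by convexity and a partition of unity.

Apply (7) on each slice, and extend $w$ by zero on $L^\perp$. Near $\operatorname{supp}\psi$ we get $w=O(1)$ and $(E-\mathcal Lw)|_L=O(K^{-1})$. The marked $\eta_a$ span the annihilator of $L$, so there
$$E=\sum_{a\text{ marked}}\eta_a\odot J_a+\mathcal Lw+O(K^{-1}),\qquad J_a=O(1).$$
Multiply this by $\vartheta\psi$ and use
$$\vartheta\psi\,\mathcal Lw=\mathcal L(\vartheta\psi w)-\vartheta\,d\psi\odot w+O(K^{-1}).$$
The form $\vartheta\,d\psi$ is a sum of multiples of the $\eta_a$, and the coefficient of $\eta_a$ vanishes unless $(X,t_a)\in\Omega_a^r$. Summing over $\psi$ and $\vartheta$ proves the decomposition. Polytopes on which $E=0$ contribute nothing, which gives the last assertion. ∎

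### 5.3 The induction

Call a state *sparse* if it has the following four properties.

**(S1)** $A=\sum_aR_a(X,t_a)$ for some profiles $R_a$.

**(S2)** For some profiles $b_{ca},\beta_{ca}$ and some $\Gamma_c=O(1)$,
$$B^c=\sum_a\big(Kb_{ca}\,\eta_a^2+\eta_a\odot\beta_{ca}\big)(X,t_a)+K^{-1}\Gamma_c(x).$$

**(S3)** For each $c$ there are closed sets $\Sigma_{c1},\dots,\Sigma_{cN}\subset\mathbb R^d$ whose mutual distances are at least a positive constant. The profiles $b_{ca},\beta_{ca}$ are supported in
$$D_{ca}=(\Sigma_{ca}\times\mathbb T)\cap\big\{(X,t):t\in I_{ca},\text{ or }X_i\in I'_{ci}\text{ for some }i\ge2\big\}.$$
For $X\in\Sigma_{ca}$ we have $\Gamma_c(x)=\Gamma_{ca}(X,t_a)$, where $\Gamma_{ca}$ is a profile.

**(S4)** $\mathcal CA-G(B)=O(K^{-2})$, and each $B^c$ is a Hessian plus a term $\Delta^c=O(K^{-3})$.

We also require that $R_a,b_{ca},\beta_{ca}$ vanish unless $x=KX$ lies in the support of the last cutoff used, or initially in $\operatorname{supp}A$.

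The state after the initial zoom is sparse, with $b_{ca}=\beta_{ca}=0$ and $\Sigma_{ca}=\emptyset$.

**Proposition 11.** One correction followed by the zoom $(2,\mathbf 1)$ carries any sparse state to a sparse state.

*Proof.* Let $\chi$ be the next cutoff. We may assume that $\beta_{ca}$ has no $dx_1$ component. To arrange this, replace $(b,\beta)$ by $(b+2K^{-1}\beta_1,\ \beta-\beta_1\eta_a)$. Put
$$\Omega_a=(\mathbb R^d\times I_a)\cup\bigcup_cD_{ca}.$$

**Step 1: decomposing the defect.** Within one colour, different types have disjoint supports. Therefore (4) gives
$$G(B)=\sum_a\eta_a^2\wedge\rho_a(X,t_a)+O(K^{-1}),\qquad\rho_a=2\sum_c\big(b_{ca}\Gamma_{ca}-\beta_{ca}^2\big).$$
By (S4) and Lemma 9,
$$A=\sum_af_a\eta_a^2+\mathcal Lw_1+K^{-1}E,\qquad E=O(1),$$
where $f_a=0$ unless $(X,t_a)\in\Omega_a$.

Restrict the identity $\mathcal CE=K\mathcal CA-K\sum\eta_a^2\wedge\nabla^2f_a$ to $L(x)$. For each type, either $\eta_a$ vanishes on $L(x)$, or $f_a$ and all $b_{ca},\beta_{ca}$ vanish near $x$. Hence on $L(x)$
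$$\mathcal CE=K\big(\mathcal CA-G(B)\big)+K^{-1}G(\Gamma),$$
and the right side is $O(K^{-1})$. For any constant $r>0$, Lemma 10 now gives
$$A=\sum_a\big(f_a\eta_a^2+K^{-1}\eta_a\odot J_a\big)+\mathcal Lw_2+O(K^{-2}).\tag{8}$$
Here $f_a,J_a$ vanish unless $(X,t_a)\in\Omega_a^r$. For large $K$, all terms are supported where $\chi=1$.

**Step 2: assigning colours.** In $\mathbb R^d\times\mathbb T^d$ define
$$Y_{ca}=\{(X,y):(X,\eta_a\cdot y)\in D_{ca}\}\cup\{(X,y):z\in P_{ca}^{\epsilon_0}\}.$$
The first set projects into $Z_c^{\epsilon_0}$. By (S3) and the choice of $\epsilon_0$, there is a constant $r>0$ such that $Y_{c1},\dots,Y_{cN}$ have mutual distances at least $9r$, for every $c$. Use this $r$ in Step 1.

The $P_{ca}$ cover $S_a$, and $\eta_a$ has first entry $1$. So $(X,\eta_a\cdot y)\in\Omega_a^{2r}$ implies $(X,y)\in\bigcup_cY_{ca}^{2r}$.

By mollifying indicator functions, choose $O(1)$ functions with values in $[0,1]$ as follows:

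- $\zeta_a(X,t)$ equals $1$ on $\Omega_a^r$ and is supported in $\Omega_a^{2r}$;
- $\tau_{ca}(X,y)$ equals $1$ on $Y_{ca}^{2r}$ and is supported in $Y_{ca}^{3r}$.

Define
$$\omega_{ca}(x)=\chi(x)\,\zeta_a(X,t_a)\,\frac{\tau_{ca}(X,x)}{\big(\sum_{c'}\tau_{c'a}(X,x)^2\big)^{1/2}},\qquad\Sigma'_{ca}=\{x:(x/K,x)\in Y_{ca}^{3r}\}.$$
The denominator is at least $1$ on the support of $\zeta_a(X,t_a)$. Thus $\omega_{ca}=O(1)$ and $\sum_c\omega_{ca}^2=\chi^2\zeta_a^2$. Also $2\epsilon_0\le\langle\zeta_a^2\rangle\le1$.

For fixed $c$, the sets $\Sigma'_{ca}$ have mutual distances at least $r$. The set $\Sigma'_{ca}$ contains the supports of $\omega_{ca}$, $b_{ca}(X,t_a)$ and $\beta_{ca}(X,t_a)$. On it, $B^c$ therefore equals the $\eta_a$-adapted tensor $Kb_{ca}\eta_a^2+\eta_a\odot\beta_{ca}+K^{-1}\Gamma_c$.

**Step 3: concentrating the old Hessian.** Fix $c,a$. Write $\eta=\eta_a$, and let $b,\beta,\dot b,\dot\beta$ denote $b_{ca},\beta_{ca}$ and their $t$-derivatives, evaluated at $(X,t_a)$. As functions of $x$, they satisfy
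$$db=\dot b\,\eta+O(K^{-1}),\qquad d\beta_i=\dot\beta_i\,\eta+O(K^{-1}).$$

Choose smooth periodic functions $\sigma,\sigma_2,\dots,\sigma_d$. Require $\sigma'=1$ outside the closed middle half of $I_{ca}$, and $\sigma=0$ on a subarc $I^0_{ca}$ of that middle half. Require $\sigma_i'=1$ outside the closed middle half of $I'_{ci}$. Put
$$p=\sum_{i\ge2}\beta_i\sigma_i(x_i),\qquad\dot p=\sum_{i\ge2}\dot\beta_i\sigma_i(x_i),$$
$$\Psi^0_{ca}(x,t)=-\tfrac12b\,\sigma(t)^2-p\,\sigma(t)+K^{-1}\big(\tfrac13\dot b\,\sigma(t)^3+\dot p\,\sigma(t)^2\big).$$

Let $\mathcal O_{ca}$ be the open set where $t,x_2,\dots,x_d$ all lie outside their respective middle halves. On this set,
$$b+\partial_t^2\Psi^0_{ca}=2K^{-1}(\dot b\sigma+\dot p),\qquad\beta+d_x\partial_t\Psi^0_{ca}=-(\dot b\sigma+\dot p)\eta+O(K^{-1}).$$
Since $\eta\odot\eta=2\eta^2$, it follows that
$$K(b+\partial_t^2\Psi^0_{ca})\eta^2+\eta\odot(\beta+d_x\partial_t\Psi^0_{ca})=O(K^{-1})\quad\text{on }\mathcal O_{ca}.\tag{9}$$
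The energy $\mathsf E_{ca}$ and flux $\mathsf J_{ca}$ of $\Psi^0_{ca}$ are $O(1)$. They are supported where $\chi\zeta_a=1$.

**Step 4: the correction.** For a large constant $\Lambda$, let $\Psi^1_{ca}$ be given by Lemma 7 with
$$I=I^0_{ca},\qquad\omega=\omega_{ca},\qquad f=\frac{\Lambda}{\langle\zeta_a^2\rangle}+f_a-\sum_{c'}\mathsf E_{c'a},\qquad J=J_a-\sum_{c'}\mathsf J_{c'a}.$$
Put $\Psi_{ca}=\Psi^0_{ca}+\Psi^1_{ca}$. Energies and fluxes add, because $\Psi^0_{ca}=0$ for $t\in I^0_{ca}$. Define
$$v^c(x)=\sum_aK^{-1}\Psi_{ca}(x,Kt_a),\qquad H=\Lambda\sum_a\eta_a^2.$$
The summands of $v^c$ are supported in the separated sets $\Sigma'_{ca}$. So Lemma 6 applies to each separately and gives
$$Q_B(v)+\mathcal Lw_3=\sum_a\Big[\Big(\frac{\Lambda\chi^2\zeta_a^2}{\langle\zeta_a^2\rangle}+f_a\Big)\eta_a^2+K^{-1}\eta_a\odot J_a\Big]+K^{-2}\sum_{c,a}R_{ca}(x,Kt_a).\tag{10}$$

The cutoff $\chi$ is an $O(1)$ function of $X$. Hence there is a mean-zero profile $\Phi_a(X,t)$ with $\partial_t^2\Phi_a=\Lambda\chi^2(1-\zeta_a^2/\langle\zeta_a^2\rangle)$. Evaluating at $(X,t_a)$, we have
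$$\partial_t^2\Phi_a\,\eta_a^2=\mathcal L\Big(\tfrac12\partial_t\Phi_a\,\eta_a-\tfrac1{2K}d_X\Phi_a\Big)+K^{-2}\nabla_X^2\Phi_a.\tag{11}$$
Combining (8), (10) and (11) gives a 1-form $w$ and profiles $R'_a$ with
$$A+\chi^2H-Q_B(v)-\mathcal Lw=K^{-2}\sum_aR'_a(x,Kt_a).\tag{12}$$
The $O(K^{-2})$ terms of (8) and (11) are included in $R_1'$ as terms independent of $t$. Everything is supported in $\operatorname{supp}\chi$.

**Step 5: the new state.** The zoom $(2,\mathbf 1)$ multiplies the components of $A$ by $K^2$ and leaves those of $B$ and $\mathcal CA$ unchanged. The old variables $(x,Kt_a)$ become the new $(X,t_a)$. Thus (12) gives (S1).

Choose a fixed smooth periodic cutoff $\kappa_{ca}(x,t)$ that equals $1$ near the complement of $\mathcal O_{ca}$ and is supported where $t\in I_{ca}$ or some $x_i\in I'_{ci}$. In the notation of Step 3, put
$$\Theta=K(b+\partial_t^2\Psi_{ca})\eta^2+\eta\odot(\beta+d_x\partial_t\Psi_{ca}),$$
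and define
$$b'_{ca}=\kappa_{ca}(b+\partial_t^2\Psi_{ca}),\qquad\beta'_{ca}=\kappa_{ca}(\beta+d_x\partial_t\Psi_{ca}),$$
$$\Gamma'_{ca}=\Gamma_c+\nabla_x^2\Psi_{ca}+K(1-\kappa_{ca})\Theta.$$
These are profiles, by (9) and because $\Psi^1_{ca}=0$ on $\mathcal O_{ca}$. The $x$-supports of $b'_{ca}$, $\beta'_{ca}$ and $\Gamma'_{ca}-\Gamma_c$ lie in $\Sigma'_{ca}$. By (2), properties (S2) and (S3) hold with these sets and with
$$\Gamma'_c=\Gamma_c+\sum_a\big(\Gamma'_{ca}(x,Kt_a)-\Gamma_c\big).$$

Finally, $\Delta^c$ is unchanged. By (1) and (4), the correction changes $\mathcal CA-G(B)$ by exactly
$$\mathcal C(\chi^2H)+2\sum_c\big(\mathcal C(v^c\Delta^c)-\Delta^c\wedge\nabla^2v^c\big).$$
The first term is $O(K^{-2})$. As functions of the new coordinates, $v,\nabla v,\nabla^2v$ are $O(K)$, while $\Delta^c=O(K^{-3})$ already in the old coordinates. So the sum is $O(K^{-2})$ in the new coordinates. This proves (S4). ∎

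**Proof of Theorem 1.** Sparse states have $A,B=O(K)$. By Proposition 11, $(2n,(n+2)\mathbf 1)$ is therefore attainable for every $n$ when $k=2d-1$. Lemma 5 gives $\mathrm{Stage}(d,2d-1,\alpha)$ for all $\alpha\in(0,1)$, and Proposition 4 applies. The improvement for $d\le4$ was proved in Section 4. ∎

## 6. Proof of Proposition 4

From now on $O(\cdot)$ has its usual pointwise meaning. Let $\mathbb B_r$ be the ball of radius $r$ about $0$ in $\mathbb R^d$. Assume $\mathrm{Stage}(d,k,\alpha)$.

**Lemma 12.** Given $\gamma\ge1$ and $\varepsilon>0$, there are $\delta_0>0$ and a smooth symmetric tensor $F$, supported in $\overline{\mathbb B}_2$ with $|F|\le\varepsilon$, having the following property.

Let $u\in C^{1,\alpha}(\overline{\mathbb B}_4,\mathbb R^{d+k})$ satisfy $u^*e\in C^{2\alpha}$ and $\gamma^{-1}e\le u^*e\le\gamma e$. Let $E\in C^{2\alpha}$ be a symmetric tensor supported in $\mathbb B_1$, with $|E|\le\delta_0$. Then there are maps $\tilde u\in C^{1,\alpha}$, arbitrarily close to $u$ in $C^0$ and equal to $u$ outside $\mathbb B_2$, with
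$$\tilde u^*e=u^*e+E+F,\qquad|\nabla\tilde u-\nabla u|\le\varepsilon.$$

*Proof.* We first fix $\mathscr B$, then $\theta,H_s,C_*$, then $\delta_0$, and last a small length $\ell_0$. Only $\ell_0$ depends on $u$ and $E$. Constants $C,C_j$ are independent of $u,E,\delta_0,\ell_0$ and the iteration index $q$. The symbol $o(\cdot)$ refers to $\ell_0\to0$, uniformly in $q$. Put
$$\delta_q=\delta_0\theta^{2\alpha q},\qquad\ell_q=\ell_0\theta^q,\qquad r_q=2-\tfrac1{q+1}.$$
Thus $\ell_q^{2\alpha}=o(\delta_q)$.

Choose cutoffs $\chi_{q,0},\dots,\chi_{q,T+1}\in C_c^\infty(\mathbb B_{r_{q+1}},[0,1])$ with $|\nabla^j\chi_{q,s}|\le C_j(q+1)^{2j}$. For a small $c_0=c_0(T)$, require $\chi_{q,0}=1$ on the $c_0(q+1)^{-2}$-neighbourhood of $\mathbb B_{r_q}$. Require each later cutoff to equal $1$ on the neighbourhood of that width of the support of its predecessor. We take $\ell_0$ so small that $2\ell_q\le c_0(q+1)^{-2}$ for all $q$. Set
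$$F_q=\delta_q\sum_{s=1}^T\chi_{q,s}^2H_s,\qquad F=\sum_{q\geq0}F_q,\qquad g_q=u^*e+E+\sum_{p<q}F_p.$$
The series converges in $C^\infty$ and does not depend on $\ell_0$. For small $\delta_0$ we have $|F|\le\varepsilon$. The $g_q$ are uniformly bounded in $C^{2\alpha}$.

Starting with $u_0=u$, we construct $C^1$ maps $u_q$, equal to $u$ outside $\mathbb B_{r_q}$, such that
$$|u_q^*e-g_q|\le\delta_q,\qquad|\nabla u_q(x)-\nabla u_q(x')|\le\delta_q^{1/2}\ \text{ if }|x-x'|\le\ell_q,\tag{13}$$
$$\ell_q^{-1}|u_{q+1}-u_q|+|\nabla u_{q+1}-\nabla u_q|\le C\delta_q^{1/2}.\tag{14}$$
For $q=0$, (13) holds when $\ell_0$ is small. Given $u_q$, write $\ell=\ell_q$, $\delta=\delta_q$ and $\kappa=\chi_{q,T+1}$.

*Mollification.* On $\mathbb B_3$, put $\bar u=u_q*\varphi_\ell$ and $D=g_q*\varphi_\ell-\bar u^*e$, where $\varphi_\ell$ is a standard even mollifier. From (13),
$$\ell^{-1}|\bar u-u_q|+|\nabla\bar u-\nabla u_q|\le C\delta^{1/2},$$
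$$|\nabla^{j+1}\bar u|\le C_j\delta^{1/2}\ell^{-j}\quad(j\ge1),\qquad|\nabla^jD|\le C_j\delta\ell^{-j}\quad(j\ge0).$$
For the last bound, note that the commutator $(u_q^*e)*\varphi_\ell-\bar u^*e$ is unchanged when a constant matrix is subtracted from $\nabla u_q$. To estimate it at $x$, subtract $\nabla u_q(x)$. The same argument applied to $u$ gives $|D|=O(\ell^{2\alpha})=o(\delta)$ outside $\mathbb B_{r_q+\ell}$.

*Frames.* Since the ball is contractible, $u$ has a continuous orthonormal normal frame. Fix a close polynomial approximation of it. By (14), $\nabla\bar u$ is uniformly close to $\nabla u$ if $\delta_0$ is small. Projection and the Gram–Schmidt process then turn the polynomial frame into an orthonormal normal frame $\nu_1,\dots,\nu_k$ of $\bar u$.

Put $\mathcal T=\nabla\bar u\,(\bar u^*e)^{-1}$. For small $\ell_0$, all derivatives of order $j\geq1$ of the polynomial frame are at most $\delta^{1/2}\ell^{-j}$. The chain rule gives
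$$|\mathcal T|\le C,\qquad|\nabla^j\nu_c|+|\nabla^j\mathcal T|\le C_j\delta^{1/2}\ell^{-j}\quad(j\ge1).$$

*Perturbation.* As functions of $x/\ell$, the data
$$A=\delta^{-1}\chi_{q,0}D,\qquad B^c=\ell\delta^{-1/2}\kappa\,\nu_c\cdot\nabla^2\bar u,\qquad\chi_{q,1},\dots,\chi_{q,T}$$
satisfy the nesting condition. They lie in a bounded set $\mathscr B$ depending only on $d,k,\gamma,T$.

Apply $\mathrm{Stage}(d,k,\alpha)$ with a parameter $\varepsilon_1\le\frac12$ satisfying $(C_1+1)\varepsilon_1^{1-\alpha}\le\frac12$, where $C_1$ is the constant in the bound for $\nabla^2\bar u$. Define
$$\psi=\ell\delta^{1/2}\sum_cv^c(x/\ell)\,\nu_c+\ell\delta\,\mathcal Tw(x/\ell),\qquad u_{q+1}=u_q+\kappa(\bar u-u_q)+\psi.$$
Then (14) holds, and $u_{q+1}=u$ outside $\mathbb B_{r_{q+1}}$.

We have $|\nabla\psi-\delta^{1/2}\sum_c\nu_c\otimes dv^c|\le C\delta$, and
$$(\bar u+\psi)^*e-\bar u^*e=\mathcal L(\psi\cdot d\bar u)-2\psi\cdot\nabla^2\bar u+(\nabla\psi)^T\nabla\psi.$$
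The right side differs from $\delta\,(Q_B(v)+\mathcal Lw)(x/\ell)$ by at most $C\delta^{3/2}$. Consequently,
$$|(\bar u+\psi)^*e-\bar u^*e-\chi_{q,0}D-F_q|\le\tfrac12\delta_{q+1}+C\delta^{3/2}.\tag{15}$$
For small $\delta_0$ we also have
$$|\nabla^2(\bar u+\psi)|\le\delta^{1/2}\ell^{-1}\big(C_1+\tfrac12\theta^{\alpha-1}+C\delta^{1/2}\big)\le\delta_{q+1}^{1/2}\ell_{q+1}^{-1}.\tag{16}$$

*Verification of (13).* On the $2\ell$-neighbourhood of $\operatorname{supp}\chi_{q,T}$ we have $u_{q+1}=\bar u+\psi$. Both $g_q*\varphi_\ell-g_q$ and $(1-\chi_{q,0})D$ are $o(\delta)$. So (15) and (16) give (13) at level $q+1$ in this region, when $\delta_0$ and then $\ell_0$ are small.

Outside $\operatorname{supp}\chi_{q,T}$ we have $g_{q+1}=u^*e$, $\bar u=u*\varphi_\ell$, and
$$\nabla u_{q+1}=(1-\kappa)\nabla u+\kappa\nabla\bar u+(\bar u-u)\otimes\nabla\kappa.$$
The last term is $O(\ell^{1+\alpha}(q+1)^2)=o(\delta)$, since $\alpha<1$. Also $\nabla\bar u-\nabla u=o(\delta^{1/2})$. Therefore
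$$u_{q+1}^*e=(1-\kappa)u^*e+\kappa\,\bar u^*e-\kappa(1-\kappa)(\bar u-u)^*e+o(\delta)=u^*e+o(\delta),$$
and $\nabla u_{q+1}$ oscillates by $o(\delta^{1/2})$ over distances at most $\ell$. Every segment of length at most $\ell_{q+1}$ lies in one of the two regions. This completes the induction.

*The limit.* By (14), $u_q$ converges in $C^1$ to a map $\tilde u$ with the required metric. It satisfies $|\tilde u-u|\le C\ell_0$ and $|\nabla\tilde u-\nabla u|\le C\delta_0^{1/2}\le\varepsilon$. If $\ell_{q+1}<|x-x'|\le\ell_q$, then (13) and (14) give
$$|\nabla\tilde u(x)-\nabla\tilde u(x')|\le C\delta_q^{1/2}\le C\delta_0^{1/2}(\theta\ell_0)^{-\alpha}|x-x'|^\alpha.$$
Hence $\tilde u\in C^{1,\alpha}$, with no loss of exponent. ∎

We now use the Nash–Kuiper theorem [N, Ku]. It states that on a compact manifold, possibly with boundary, with a continuous metric, every strictly short $C^1$ immersion or embedding into Euclidean space of codimension at least one is a uniform limit of $C^1$ isometric immersions or embeddings, respectively.

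**Proof of Proposition 4.** Work on a compact neighbourhood of $M$ with smooth, possibly empty, boundary. Choose finitely many interior charts $\overline{\mathbb B}_4$ whose unit balls cover $M$. Choose smooth functions $\phi_i$, supported in these unit balls, with $\sum\phi_i=1$ near $M$. Fix $\gamma$ such that $2\gamma^{-1}e\le g\le\frac\gamma2e$ in every chart.

Lemma 12, with $\varepsilon$ small, provides $\delta_0$ and a tensor $F^{(i)}$ in each chart. The map $u$ is still strictly short for $g'=g-\sum F^{(i)}$. Apply the Nash–Kuiper theorem to $g'$ and smooth the result in $C^1$. This gives a smooth immersion $u'$, as close to $u$ as we wish, for which the $C^{2\alpha}$ tensor $E=g'-u'^*e$ is uniformly as small as we wish. It is an embedding if $u$ is.

Starting from $u'$, apply Lemma 12 in each chart in turn, with the tensor $\phi_iE$. Every intermediate metric is $C^{2\alpha}$ and lies between $g/2$ and $2g$, so the hypotheses persist. The final map $\tilde u$ is $C^{1,\alpha}$ and induces $g$ near $M$. It can be taken arbitrarily close to $u'$ in $C^0$.

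For small $\varepsilon$ we also have $|d\tilde u-du'|_g\le\frac14$, while $u'^*e\ge g/2$. Hence $\tilde u$ separates any two points closer than a distance depending only on $u'$ and $g$. If $u'$ is an embedding, $C^0$-closeness separates all other pairs. ∎

## 7. Proof of Theorem 3

**(a)** Let $\bar p_j$ be the degree $4j$ part of the inverse of the total Pontryagin form. It equals $P(\Omega)$, where $\Omega$ is the curvature form and $P$ is an invariant polynomial of degree $2j$ on $\mathfrak{gl}_d$. By Chern and Simons [ChS, §5], $\bar p_j$ vanishes identically for any metric induced by a smooth immersion into Euclidean space of codimension $k<2j$.

Take the product metric $g$ on $\mathbb{CP}^{2j}\times\mathbb R^{d-4j}$. The inverse Pontryagin class of $\mathbb{CP}^{2j}$ is $(1+x^2)^{-2j-1}$, whose $x^{2j}$ coefficient is nonzero. By homogeneity, $\bar p_j(g)$ vanishes nowhere.

Suppose a coordinate ball has a $C^{1,\alpha}$ isometric immersion $u$ of codimension $k$. On a smaller ball put $g_\ell=(u*\varphi_\ell)^*e$. The commutator estimate used in Section 6 gives $\|g_\ell-g\|_{C^m}=O(\ell^{2\alpha-m})$ for $m=0,1,2$.

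The difference $\omega$ of the two Levi-Civita connections is therefore $O(\ell^{2\alpha-1})$. The curvatures $\Omega_s$ along the segment joining these connections are $O(\ell^{2\alpha-2})$. The transgression formula reads
$$\bar p_j(g_\ell)-\bar p_j(g)=d\Big(2j\int_0^1P(\omega,\Omega_s,\dots,\Omega_s)\,ds\Big).$$
The form in parentheses is $O(\ell^{1-4j(1-\alpha)})$, which tends to zero. Since $\bar p_j(g_\ell)=0$, we get $\bar p_j(g)=0$ in distributions, a contradiction. The ball does have strictly short embeddings, obtained by scaling its coordinates, so $\mathrm{Flex}(d,k,\alpha)$ fails.

**(b)** Suppose such an immersion $u$ exists. Compose it with the orthogonal projection onto its tangent space at $0$. The result is a $C^1$ local diffeomorphism inducing the metric $g+O(|x|^{2\alpha'})$. Hence the $g$-ball of radius $s$ about $0$ has volume $|\mathbb B_1|s^d(1+O(s^{2\alpha'}))$.

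On the other hand, this ball is $\mathbb B_r$, where $s=r+r^{1+2\alpha}/(1+2\alpha)$. Direct integration gives its volume as
$$|\mathbb B_1|s^d\Big(1+\frac{2\alpha d(d-1)}{(d+2\alpha)(1+2\alpha)}\,s^{2\alpha}+o(s^{2\alpha})\Big).$$
This contradicts $\alpha'>\alpha$.

**(c)** For $k=2d-1$, the image of $B\mapsto G(B)$ is a semialgebraic cone of dimension at most $(2d-1)d_*$. For $d\ge13$, this is smaller than $d^2(d^2-1)/12$, the dimension of the space of algebraic curvature tensors. So the closure of the image is nowhere dense.

If the curvature tensor lies outside this closure at one point, it does so nearby. But a $C^{1,1}$ isometric immersion of a smooth metric satisfies the Gauss equation almost everywhere, because the second identity in (4) extends to $W^{2,2}$ by approximation. The Gauss equation places the curvature tensor in the image of $G$, a contradiction. ∎
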